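\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\title{An action functional for the second class particle\\ of the asymmetric exclusion process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\eps{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newenvironment{proofof}[2]{\par\medskip\noindent{\em Proof of #1 \ref{#2}.}}{\hfill$\square$\par\medskip}
\newcommand{\head}[1]{\par\medskip\noindent\textbf{#1}}

\begin{document}
\maketitle

\begin{abstract}
We determine the exponential decay rate of both tails of the position of a second class particle in the partially asymmetric simple exclusion process, for an arbitrary macroscopic initial profile. The rate is the value of an obstacle problem, in which an antishock is charged its entropy production and each overtaken particle is charged $\log(p/q)$. We solve this problem for two-sided Bernoulli data. This gives the exact exponential decay of the stationary two-point function and the large deviations of a microscopic shock.
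\end{abstract}

\section{Introduction}

Fix $p>q>0$ with $p-q=1$, and set $\kappa=\log(p/q)$. In the asymmetric simple exclusion process (ASEP) on $\Z$, particles jump to vacant neighbouring sites, at rate $p$ to the right and $q$ to the left. Under Euler scaling the density converges (\cite{rez}) to the entropy solution of
\begin{equation}\label{law}
\partial_t\rho+\partial_xf(\rho)=0,\qquad f(\rho)=\rho(1-\rho).
\end{equation}
Two copies of ASEP that differ at the origin can be coupled so as to differ at a single site $Q_t$ at all times. This {\em second class particle} is the microscopic version of a generalized characteristic of \eqref{law}. It marks the location of a shock, and in equilibrium its law is the normalized two-point function. The problem considered here is to find
\begin{equation}\label{problem}
\lim_{N\to\infty}N^{-1}\log\P(Q_N>xN).
\end{equation}

The typical behaviour of $Q_t$ is well understood. It follows characteristics and shocks (\cite{fer,rez2}), and selects a characteristic at random in a rarefaction fan (see \cite{fk} for $q=0$). Its fluctuations are Gaussian at a shock (\cite{ff}) and of order $t^{2/3}$ in equilibrium (\cite{bs}). Less is known about large deviations. In equilibrium there are exponential upper bounds: see \cite{ss} and the related last passage estimates of \cite{ejs} for $q=0$, and \cite{ls} for $q>0$. Exact formulas for the law of $Q_t$ exist for the step initial condition (\cite{tw}), and for product shock measures with fugacity ratio $p/q$, where $Q$ is a random walk (\cite{bes,bfkr}). To our knowledge the limit \eqref{problem} has remained undetermined for $q>0$, even in equilibrium and for a generic Bernoulli shock.

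For the density field, Jensen and Varadhan (\cite{jen,var}) identified the cost of a deviation as the positive entropy production of a weak solution of \eqref{law}. Quastel and Tsai (\cite{qt}) proved a full large deviation principle for $q=0$ from exact formulas. Results on the density do not by themselves answer \eqref{problem}, because one particle is invisible at that scale. Indeed the Jensen--Varadhan functional does not depend on $q$, while the answer to \eqref{problem} does.

Our starting point is Bahadoran's computation (\cite{bah}) of the quasi-potential for \eqref{law} with boundary conditions; see also \cite{bcm} for the torus. There the cheapest way to create a fluctuation is the space-time reversal of an entropy solution. In the shock regime this path carries one antishock, and its optimality is proved by bounding the entropy production along a generalized characteristic by an integral over a fixed interval of densities. We use both parts of this idea. Time reversal, performed on the particle system, gives the probability of a short piece of antishock. These pieces are then strung along a curve that steers the second class particle. The bound over a fixed interval solves the resulting variational problem for Bernoulli data.

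Theorem \ref{th_general} gives the limit \eqref{problem} for every initial profile. Theorem \ref{th_bern} makes it explicit for two-sided Bernoulli data. Two consequences are the exponential decay rate of the stationary two-point function, and a range of velocities in which the domain wall picture of \cite{ksks}, where a shock performs a random walk, is exact at the level of large deviations.

The rate function can be described as follows. The second class particle separates the points whose height is determined by the left half of the initial data from those determined by the right half. To bring it beyond $xN$, one draws a curve from the left half-line to $x$ and slows the current across it with an antishock. The height along the curve should stay below the height that the right half of the data would produce there. When $q>0$ this constraint may be violated, because the second class particle can overtake other particles at a price $\kappa$ each. The rate is the least total of these two costs. Beyond speed $1$ one also pays for making a free random walk move too fast.

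Describing a deviation by a slowed curve is familiar in last passage percolation, see \cite{ddv}. ASEP has no last passage representation. In its place we use the estimate of Bal\'azs and Sepp\"al\"ainen (\cite{bs}) on the rank of a tagged discrepancy, from which we derive a union bound over wedge initial conditions and a Harnack inequality.

Section \ref{sec_results} contains the definitions and the statements. Theorem \ref{th_general} is proved in Section \ref{sec_slow} for $x<1$ and in Section \ref{sec_fast} for $x\geq1$. In each case some preliminary estimates are followed by the upper bound and then by the lower bound. Appendix \ref{sec_bern} computes the minimizers for Bernoulli data.

\section{The setting and results}\label{sec_results}

\head{Dynamics and heights.}
Each bond $(y,y+1)$ carries two independent Poisson processes of {\em marks}, with rates $p$ and $q$. A mark of the first (resp. second) kind moves a particle across the bond to the right (resp. left), if exclusion allows it. All configurations $\eta\in\{0,1\}^\Z$ evolve with the same marks. This preserves the sitewise order. When $\eta\leq\zeta$, the sites where they differ are called {\em discrepancies}. If $\eta_0(z)=0$, the second class particle started at $z$ in $\eta_0$ is the discrepancy $Q_t$ between the evolutions of $\eta_0$ and $\eta_0+\delta_z$. Its jump rates lie in $[q,p]$ in each direction.

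A height function of $\eta$ is a map $H:\Z\to\Z$ with $H(y-1)-H(y)=\eta(y)$, interpolated linearly. The value $H_t(y)$ gains (resp. loses) one when a particle crosses $(y,y+1)$ to the right (resp. left). The two kinds of marks replace $H(y)$ respectively by
\[
\min\{H(y-1),H(y+1)+1\}\quad\mbox{and}\quad\max\{H(y-1)-1,H(y+1)\}.
\]
Hence the evolution of heights preserves order and commutes with the addition of integers. Write $y^-=\max(-y,0)$. The {\em wedge} $W^z_t$ is the height function started from $y\mapsto(y-z)^-$, and $W_t=W^0_t$. For every $H$ and $z\in\Z$,
\begin{equation}\label{wedge_bound}
H_t\leq H_0(z)+W^z_t.
\end{equation}
Influence can travel across $n$ bonds only along a chain of $n$ successive marks on consecutive bonds. From a given bond and in a given direction, such a chain occurs before time $t$ with probability at most
\begin{equation}\label{chain}
\left(e(p+q)t/n\right)^n.
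\end{equation}

\head{Hydrodynamic limit.}
A {\em profile} is a nonincreasing $1$-Lipschitz function $u$ on $\R$. Its density is $-u'$. Set
\[
f^*(v)=\max_{\rho\in[0,1]}[f(\rho)-v\rho],\qquad
S_su(y)=\inf_{z\in\R}\Big[u(z)+sf^*\Big(\frac{y-z}{s}\Big)\Big].
\]
Thus $f^*(v)=(1-v)^2/4$ for $|v|\leq1$, and $f^*(v)=v^-$ otherwise. The semigroup $S$ commutes with infima and has propagation speed $1$. We use the hydrodynamic limit (\cite{rez,bgrs}) in its integrated form:

\medskip\noindent
(HL) {\em If $N^{-1}H^N_0(N\cdot)\to u$ locally uniformly, then for each $s>0$, $N^{-1}H^N_{sN}(N\cdot)\to S_su$ locally uniformly, in probability.}

\head{Cost of an antishock.}
Let $h(\rho)=\rho\log\rho+(1-\rho)\log(1-\rho)$, so that $h''=1/f$. For $v,j\in\R$ define
\begin{equation}\label{def_pi}
\Pi(v,j)=\int_0^1h''(\rho)\,[f(\rho)-v\rho-j]^+\,d\rho.
\end{equation}
When $v^-\leq j<f^*(v)$, this is the entropy production per unit time of the antishock with velocity $v$ along which the height grows at rate $j$. The function $\Pi$ is convex, lower semicontinuous and nonincreasing in each variable. It vanishes for $j\geq f^*(v)$, is at most $1$ for $j\geq v^-$, and is infinite for $j<v^-$. Also
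\begin{equation}\label{pi_shift}
\Pi(v+b,j)\leq\Pi(v,j)\leq\Pi(v+b,j-b),\qquad b\geq0.
\end{equation}

\head{The rate function.}
Let $u$ be a profile with $u(0)=0$. Let $u^+$ equal $u$ on $[0,\infty)$ and $-y$ on $(-\infty,0]$. The {\em obstacle} is
\[
U(s,y)=S_su^+(y)\geq S_su(y).
\]
A {\em path to $x$} is a Lipschitz map $(\xi,\phi):[0,1]\to\R^2$ with $\xi(0)\leq0$, $\phi(0)=u(\xi(0))$ and $\xi(1)=x$. Define
\begin{equation}\label{def_J}
J_u(x)=\inf\Big\{\int_0^1\Pi(\dot\xi,\dot\phi)\,ds+\kappa\max_{s\in[0,1]}\big[\phi(s)-U(s,\xi(s))\big]^+\Big\},
\end{equation}
where the infimum runs over paths to $x$. Let
\[
R(x)=\sup_{\lambda\in\R}\big[\lambda x-p(e^\lambda-1)-q(e^{-\lambda}-1)\big]
\]
be the rate function of the free walk $X$ with jump rates $p$ and $q$.

\begin{theorem}\label{th_general}
Let $\eta^N_0$ be deterministic configurations with $\eta_0^N(0)=0$. Assume that their heights, normalized by $H^N_0(0)=0$, satisfy $N^{-1}H_0^N(N\cdot)\to u$ locally uniformly. Let $Q$ be the second class particle started at $0$. Then for every $x\in\R$,
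\begin{equation}\label{main}
\lim_{N\to\infty}\frac1N\log\P(Q_N>xN)=-I_u(x),\qquad I_u(x):=J_u(x)+R(x)1_{\{x>1\}}.
\end{equation}
For $x\geq1$ we have $J_u(x)=-\kappa U(1,x)$. The left tail $\P(Q_N<xN)$ decays at rate $I_{\bar u}(-x)$, where $\bar u(y)=u(-y)-y$.
\end{theorem}

The last statement follows from the first by exchanging particles with holes and reflecting space. We therefore discuss right tails only.

\head{Bernoulli data.}
Now let the variables $\eta_0(y)$, $y\neq0$, be independent, with mean $\rho_l\in(0,1)$ for $y<0$ and $\rho_r\in(0,1)$ for $y>0$. Put
\[
\varrho(\theta)=\frac{e^\theta}{1+e^\theta},\qquad j_v(\theta)=f(\varrho(\theta))-v\varrho(\theta),\qquad \theta_l=h'(\rho_l),\quad\theta_r=h'(\rho_r).
\]
The largest typical velocity is $v_0=1-\min(\rho_l,\rho_r)-\rho_r$. For $v_0<v<1$, define $\mu=\min(\bar\mu,\kappa)$ and then $a=\min(\bar a,\theta_l)$, where $\bar\mu>0$ and $\bar a$ are the unique solutions of
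\begin{equation}\label{roots}
\varrho\big(\min(\theta_l,\theta_r-\bar\mu)-\bar\mu\big)+\varrho(\theta_r-\bar\mu)=1-v,\qquad
\varrho(\bar a)+\varrho(\bar a-\mu)=1-v.
\end{equation}
Set $I(v)=0$ for $v\leq v_0$, and
\begin{equation}\label{def_I}
I(v)=\begin{cases}
\displaystyle\int_{a-\mu}^{a}j_v(\theta)\,d\theta-\int_{\theta_r-\mu}^{\theta_r}j_v(\theta)\,d\theta&\mbox{if }v_0<v<1,\\[3mm]
\displaystyle R(v)-\int_{\theta_r-\kappa}^{\theta_r}j_v(\theta)\,d\theta&\mbox{if }v\geq1.
\end{cases}
\end{equation}
These integrals are elementary: $\varrho(\theta)-v\log(1+e^\theta)$ is a primitive of $j_v$.

\begin{theorem}\label{th_bern}
For Bernoulli data and every $v\in\R$, $t^{-1}\log\P(Q_t>vt)\to-I(v)$ as $t\to\infty$. The function $I$ is strictly increasing on $[v_0,\infty)$, and for $v>v_0$,
\begin{equation}\label{local}
\lim_{t\to\infty}\frac1t\log\P(Q_t=\lfloor vt\rfloor)=-I(v).
\end{equation}
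\end{theorem}

The symmetry $(\rho_l,\rho_r,v)\mapsto(1-\rho_r,1-\rho_l,-v)$ gives the left tail. For $\rho_l\leq\rho_r$ the two tails together form a full large deviation principle for $Q_t/t$.

\begin{corollary}\label{cor}
(i) For the stationary process with density $\rho=\rho_l=\rho_r$ and $v>v_0=1-2\rho$,
\[
\lim_{t\to\infty}\frac1t\log{\rm Cov}\big(\eta_t(\lfloor vt\rfloor),\eta_0(0)\big)=-I(v),
\]
and $I(v)\sim(v-v_0)^3/(27f(\rho))$ as $v\downarrow v_0$.

(ii) Let $\rho_l<\rho_r$ and $\mu_1=\min(\kappa,\theta_r-\theta_l)$. For $v_0\leq v\leq1-\varrho(\theta_l-\mu_1)-\varrho(\theta_r-\mu_1)$, $I(v)$ equals the rate function of a random walk that jumps right and left at rates
\[
D_+=\frac{f(\rho_r)}{\rho_r-\rho_l},\qquad D_-=\frac{f(\rho_l)}{\rho_r-\rho_l}.
\]
\end{corollary}

As long as $\bar\mu\leq\kappa$, the rate $I(v)$ does not depend on $q$. Overtaking contributes only beyond that point. In the KPZ variable $y=(v-v_0)t/(8f(\rho)t^2)^{1/3}$, the asymptotics in (i) read $tI(v)\sim\frac8{27}y^3$. The value $8/27\approx0.296$ agrees with the numerical tail constant $0.295$ of the Pr\"ahofer--Spohn scaling function (\cite{ps,spo}). This is only a consistency check, since we do not exchange the two limits.

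Two things are left out. We do not treat $q=0$, because our lower bound uses $\kappa<\infty$. For a general profile we obtain the tails, but not the pointwise statement \eqref{local}.

\section{The case $x<1$}\label{sec_slow}

\subsection{Ranks of discrepancies and entropy production}

We need three lemmas. Parts (i) and (ii) of the first are the rank estimate of \cite{bs}.

\begin{lemma}\label{lem_rank}
Let $\eta_0\leq\zeta_0$, and let $\mathcal F$ be the $\sigma$-field generated by $(\eta_s,\zeta_s)_{s\leq t}$.

(i) Suppose that $z$ is the rightmost discrepancy and $Q$ is the second class particle started at $z$ in $\eta_0$. Given $\mathcal F$, the probability that at least $k$ discrepancies lie strictly to the right of $Q_t$ is at most $e^{-\kappa k}$.

(ii) Suppose that $z$ is the leftmost discrepancy and $Q$ is started at $z$ in $\zeta_0-\delta_z$. Then the same bound holds for the discrepancies strictly to the left of $Q_t$.

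(iii) Suppose that $\zeta_0-\eta_0$ consists of $n$ particles and $\zeta_0(z)=0$. Let $Q$ and $Q'$ be started at $z$, in $\zeta_0$ and in $\eta_0$ respectively. Then $\P(Q_t=y)\geq e^{-\kappa n}\P(Q'_t=y)$ for all $y$.
\end{lemma}

Part (iii) is the Harnack inequality: in a lower bound we may delete particles at a cost $\kappa$ each. The next lemma says that heights cannot grow too fast at any finite cost. It is the standard one-block argument, as in \cite{jen,var}.

\begin{lemma}\label{lem_speed}
Suppose $N^{-1}H^N_0(N\cdot)\to u$ locally uniformly. For all $s,\eps,L>0$,
\[
\lim_{N\to\infty}\frac1N\log\P\big(H_{sN}(Ny)>N(S_su(y)+\eps)\mbox{ for some }|y|\leq L\big)=-\infty.
\]
\end{lemma}

The third lemma gives the probability of a piece of antishock. For $q=0$ it goes back to \cite{sep}, and for $v=0$ it was obtained from exact formulas in \cite{dz}. The proof below uses time reversal only. The counting expression that appears in it is the random walk entropy of \cite{qt}.

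\begin{lemma}\label{lem_wedge}
For all $v,j\in\R$ and $\eps>0$,
\[
\limsup_{t\to\infty}\frac1t\log\P(W_t(vt)\leq jt)\leq-\Pi(v,j)\leq\liminf_{t\to\infty}\frac1t\log\P(W_t(vt)\leq(j+\eps)t).
\]
\end{lemma}

\begin{proofof}{Lemma}{lem_rank}
A mark on a bond joining two discrepancies does not affect $(\eta,\zeta)$. Given $\mathcal F$, such marks are therefore still Poisson. In (i), rank the discrepancies $0,1,2,\ldots$ from the right. The rank of $Q$ is then a birth and death chain. While the discrepancies of ranks $k$ and $k+1$ are neighbours, it jumps from $k+1$ to $k$ at rate $p$ and from $k$ to $k+1$ at rate $q$. It makes no other jumps. The probability law proportional to $e^{-\kappa k}$ is reversible for each of these generators. The chain started from $0$ can be coupled below the stationary one, which proves (i). Part (ii) is symmetric.

For (iii) it suffices to take $n=1$. Condition on the evolution of $\eta_0$ and $\zeta_0+\delta_z$. These have two discrepancies, and each of $Q,Q'$ sits on one of them. Their ranks are two-state chains with the same initial state and with the rates $p,q$ exchanged. Let $T$ be the time up to $t$ that the two discrepancies spend as neighbours, and $c=1-e^{-(p+q)T}$. The two chains end in the other state with probabilities $pc/(p+q)$ and $qc/(p+q)$, in some order. The ratio of these numbers lies in $[e^{-\kappa},e^\kappa]$, and so does the ratio of their complements.
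\end{proofof}

\begin{proofof}{Lemma}{lem_speed}
Use \eqref{wedge_bound} with $z/N$ near a minimizer in the definition of $S_su(y)$, for $y$ in a fine grid. This reduces the claim to showing that $\P(W_t(vt)>t(f^*(v)+5\eps))$ decays faster than any exponential.

Let $\ell=\lceil\eps t\rceil$ and $\overline W_s=\ell^{-1}\int_{vs}^{vs+\ell}W_s(y)\,dy$, which is within $\ell$ of $W_s(vs)$. Then
\[
\overline W_t-\overline W_0=M_t+\int_0^tV_s(\eta_s)\,ds+O(t/\ell),
\]
where
\[
V_s(\eta)=\frac1\ell\sum_{vs<y\leq vs+\ell}\big[\eta(y)(1-\eta(y+1))-v\eta(y)\big].
\]
The martingale $M$ has jumps of size at most $1/\ell$ and total jump rate $O(\ell)$. Hence $\P(M_t>\eps t)\leq e^{-ct^2}$ for some $c>0$.

It remains to bound the integral. Fix $C>0$. By \eqref{chain}, up to an error $e^{-Ct}$ we may replace $\Z$ by a torus with $n=O(t)$ sites. The uniform measure $\nu$ on its configurations is invariant. The Feynman--Kac bound (\cite[Appendix 1, Section 7]{kl}) gives, for $A>0$,
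\[
\E\exp\Big(A\int_0^tV_s(\eta_s)\,ds\Big)\leq2^ne^{t\Gamma},\qquad
\Gamma=\sup_{s,\ \nu(g^2)=1}\big\{A\,\nu(V_sg^2)-\mathcal D(g)\big\},
\]
where $\mathcal D(g)=\frac{p+q}4\sum_y\int(g(\eta^{y,y+1})-g(\eta))^2d\nu$.

Near maximizers have $\mathcal D(g)=O(A)$. Average the translates of $g^2\nu$ over the $\ell$ sites of the window. By convexity, each bond of a fixed finite marginal of this average has Dirichlet form $O(A/\ell)$. So every limit point as $t\to\infty$ is exchangeable, and is a mixture of Bernoulli measures. Hence $\limsup\Gamma\leq Af^*(v)$, and
\[
\P\Big(\int_0^tV_s(\eta_s)\,ds>t(f^*(v)+\eps)\Big)\leq e^{-Ct}+2^ne^{-A\eps t+o(t)}.
\]
Let $A\to\infty$ and then $C\to\infty$.
\end{proofof}

\begin{proofof}{Lemma}{lem_wedge}
The case $j\geq f^*(v)$ follows from (HL), and the case $j<v^-$ from $W_t(y)\geq y^-$. Otherwise let $0\leq\rho_2<\rho_1\leq1$ be the roots of $f(\rho)-v\rho=j$, and set
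\[
g(y)=\max\{f(\rho)-\rho y:\ \rho\in[0,\rho_2]\cup[\rho_1,1]\}.
\]
This profile is convex, with $g\leq f^*$ and $g(v)=j$. Its density $\rho_g=-g'$ is the rarefaction fan with an antishock from $\rho_1$ to $\rho_2$ inserted at $v$. Put $\mathcal S(g)=-\int h(\rho_g)\,dy$. The density $\rho_g$ crosses the level $\rho$ at $v$ if $\rho\in(\rho_2,\rho_1)$, and at $f'(\rho)$ otherwise. Since $\mathcal S(f^*)=1$, integration over levels and then by parts gives
\begin{equation}\label{entropy}
1-\mathcal S(g)=\int_{\rho_2}^{\rho_1}h'(\rho)(v-f'(\rho))\,d\rho=\Pi(v,j).
\end{equation}

Consider the countable set of configurations that are full near $-\infty$ and empty near $+\infty$, with heights normalized to vanish at $+\infty$. Let $\P^*$ be the law of the process with $p$ and $q$ exchanged. A jump has the same rate under $\P$ as its reversal has under $\P^*$. Each configuration has one more pair $10$ than pairs $01$, so its total jump rate under $\P$ exceeds that under $\P^*$ by $p-q=1$. Reversing trajectories, we obtain
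\begin{equation}\label{reversal}
\P_\zeta(\eta_t=\zeta')=e^{-t}\,\P^*_{\zeta'}(\eta_t=\zeta).
\end{equation}

{\em Upper bound.} Fix $C,\eps>0$. By \eqref{chain} and Lemma \ref{lem_speed}, there is $L$ such that the following holds outside an event of probability $e^{-Ct}$. The configuration has not changed outside $[-Lt,Lt]$, and $W_t(yt)\leq t(f^*(y)+\eps)$ for all $y$. By \eqref{reversal} each configuration has probability at most $e^{-t}$. Count the configurations with Mogulskii's theorem (\cite[Section 5.1]{dez}), and let $\eps\to0$ using upper semicontinuity of $\mathcal S$. The $\limsup$ in the lemma is then at most $\max(-C,\sup\mathcal S(\tilde g)-1)$. Here $\tilde g$ runs over profiles with $y^-\leq\tilde g(y)\leq f^*(y)$ and $\tilde g(v)\leq j$.

Such a $\tilde g$ equals $g$ outside the interval where $0<\rho_g<1$. On this interval, convexity of $h$ and an integration by parts give
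\[
\mathcal S(g)-\mathcal S(\tilde g)\geq\int h'(\rho_g)(g-\tilde g)'\,dy=-\int(g-\tilde g)\,d[h'(\rho_g)]\geq0.
\]
The boundary terms vanish because $g-\tilde g$ is Lipschitz and zero at the endpoints, while $h'(\rho_g)$ is at worst logarithmic. The last inequality holds because $d[h'(\rho_g)]$ is nonpositive and carried by $\{g=f^*\}\cup\{v\}$, where $g\geq\tilde g$. We conclude by \eqref{entropy}.

{\em Lower bound.} There is a set $\mathcal A$ of $e^{t\mathcal S(g)+o(t)}$ configurations that agree with the wedge outside $[-t,t]$ and have heights within $o(t)$ of $tg(\cdot/t)$. One may take the typical configurations of the product measure with density $\rho_g(\cdot/t)$.

The hydrodynamic semigroup of $\P^*$ is the mirror image of $S$. It commutes with suprema, and in unit time it lowers a line of slope $-\rho$ by $f(\rho)$. So it carries $g$ to $\max(0,-y)=y^-$. Let $\mathcal B$ be the set of configurations that agree with the wedge outside $[-Lt,Lt]$ and have heights within $\eps t$ of $W_0$. For $L$ large, (HL) and \eqref{chain} give $\P^*_{\zeta'}(\eta_t\in\mathcal B)\to1$ uniformly in $\zeta'\in\mathcal A$. By \eqref{reversal},
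\[
\sum_{\zeta\in\mathcal B}\P_\zeta(\eta_t\in\mathcal A)=e^{-t}\sum_{\zeta'\in\mathcal A}\P^*_{\zeta'}(\eta_t\in\mathcal B)\geq e^{-t\Pi(v,j)-o(t)}.
\]
A configuration of $\mathcal B$ differs from the wedge at no more than $3\eps t$ sites. So $|\mathcal B|\leq e^{t\omega(\eps)}$, with $\omega(\eps)\to0$ as $\eps\to0$. Some $\zeta\in\mathcal B$ therefore reaches $\mathcal A$ with probability at least $e^{-t(\Pi(v,j)+\omega(\eps))-o(t)}$. Its height stays within $\eps t$ of $W$, so on this event $W_t(vt)\leq(j+2\eps)t$. The last event increases with $\eps$, which completes the proof.
\end{proofof}

\subsection{Upper bound on the probability}

For $n\in\Z$ let $G_n(k)=e^{-\kappa(k-n)^+}$. This function is nonincreasing, and $G_n(k+i)\geq e^{-\kappa i}G_n(k)$ for $i\geq0$. The following inequality plays the role of a union bound over the starting point of a last passage path.

\begin{lemma}\label{lem_union}
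For a deterministic initial state and integers $z$, $n$ and $b<Q_0$,
\[
\E\big[G_n(H_t(z));\,Q_t>z\big]\leq G_n(H_0(b))+\sum_{b<y<Q_0}\E\,G_n\big(H_0(y)+W^y_t(z)\big).
\]
\end{lemma}

\begin{proofof}{Lemma}{lem_union}
Let $\check H$ and $H^\circ$ be the heights started from $H_0-1_{[Q_0,\infty)}$ and from $H_0(\min(\cdot,Q_0-1))$. Their configurations are $\eta_0+\delta_{Q_0}$ and $\eta_01_{(-\infty,Q_0)}$, and the leftmost discrepancy between them is $Q_0$. At time $t$ there are $H_t^\circ(z)-\check H_t(z)$ discrepancies at sites $\leq z$. On $\{Q_t>z\}$ all of them lie to the left of $Q_t$, and $H_t(z)=\check H_t(z)$. By Lemma \ref{lem_rank}(ii),
\[
\E\big[G_n(H_t(z));\,Q_t>z\big]\leq\E\big[G_n(\check H_t(z))e^{-\kappa(H^\circ_t(z)-\check H_t(z))}\big]\leq\E\,G_n(H^\circ_t(z)).
\]

For $b\leq y<Q_0$, let $H^y$ be the height started from the configuration $\eta_01_{(b,y]}$, normalized by $H^y_0(b)=H_0(b)$. Then $H^b\equiv H_0(b)$ and $H^{Q_0-1}\leq H^\circ$. It therefore suffices to prove
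\begin{equation}\label{increment}
\E\big[G_n(H^y_t(z))-G_n(H^{y-1}_t(z))\big]\leq\E\,G_n\big(H_0(y)+W^y_t(z)\big),
\end{equation}
and to sum over $y$.

The left side vanishes if $\eta_0(y)=0$. Otherwise $H^y_t(z)=H^{y-1}_t(z)-1_{\{Y_t\leq z\}}$, where $Y$ is the second class particle started at $y$ in $\eta_01_{(b,y-1]}$. Compare this last configuration with $1_{(-\infty,y]}$. Their rightmost discrepancy is $y$, and at time $t$ the number of their discrepancies at sites $>z$ is
\[
\Delta=H_0(y)+W^y_t(z)-H^{y-1}_t(z)+1\geq0.
\]
By Lemma \ref{lem_rank}(i), the left side of \eqref{increment} is at most $\E[G_n(H^{y-1}_t(z)-1)e^{-\kappa\Delta}]$. This is at most the right side.
\end{proofof}

Define
\[
\mathcal K(v,j)=\min_{j'\geq j}\big[\Pi(v,j')+\kappa(j'-j)\big].
\]
By \eqref{pi_shift}, $\mathcal K$ is $\kappa$-Lipschitz in each variable. For $v\geq1$ we have $\mathcal K(v,j)=\kappa j^-$. Lemma \ref{lem_wedge} and Laplace's method give
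\begin{equation}\label{laplace}
\E\,e^{-\kappa(W_t(vt)-jt)^+}\leq e^{-t\mathcal K(v,j)+o(t)}.
\end{equation}
This holds uniformly for $(v,j)$ in compact sets, because $t^{-1}$ times the logarithm of the left side is also $\kappa$-Lipschitz in each variable.

\head{Discretization.}
Fix $m\geq2$ and $L>|x|$, and let $\delta=1/m$ and $t_k=k\delta N$. Let $\mathcal G_k$ be the event that, for all $i\leq k$ and $|y|\leq(L+m+2)N$,
\[
|Q_{t_i}|\leq LN,\qquad H_0(y)-LN\leq H_{t_i}(y)\leq N\big(U(i\delta,y/N)+\delta\big).
\]
By Poisson tail bounds and Lemma \ref{lem_speed}, $\P(\mathcal G_m^c)\leq e^{-c(L)N}$ for large $N$, where $c(L)\to\infty$ as $L\to\infty$. For integers $y$ in $\mathcal Y_k=[-(L+1+m-k)N,LN]$, put
\[
A_k(y,n)=\P\big(\mathcal G_k,\ Q_{t_k}>y,\ H_{t_k}(y)=n\big).
\]
Only $O(N^2)$ of these numbers are nonzero.

Apply Lemma \ref{lem_union} between times $t_k$ and $t_{k+1}$, with $b$ the smallest integer of $\mathcal Y_k$. Use $1_{\{\cdot=n'\}}\leq G_{n'}$ and \eqref{laplace}. For $y'\in\mathcal Y_{k+1}$ this yields
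\[
A_{k+1}(y',n')\leq e^{o(N)}\sum_{y\in\mathcal Y_k}\sum_nA_k(y,n)\exp\Big[-N\delta\,\mathcal K\Big(\frac{y'-y}{N\delta},\frac{n'-n}{N\delta}\Big)\Big].
\]
The term $y=b$ has this form because $y'-b\geq N\delta$. Iterate, and let $N\to\infty$ along a subsequence. We find points $(\xi_k,\chi_k)$, $0\leq k\leq m$, with
\[
\xi_0\leq0,\qquad\chi_0=u(\xi_0),\qquad\xi_m=x,\qquad\chi_k\leq U(k\delta,\xi_k)+\delta,
\]
such that $\limsup N^{-1}\log\P(\mathcal G_m,\,Q_N>xN)\leq-\Sigma$, where
\[
\Sigma=\sum_{k<m}\delta\,\mathcal K\Big(\frac{\xi_{k+1}-\xi_k}{\delta},\frac{\chi_{k+1}-\chi_k}{\delta}\Big).
\]

\head{Construction of a path.}
Let $\xi$ interpolate the $\xi_k$ linearly. Let $\phi$ start from $\chi_0$ and have, on each step, the slope $j'$ that attains the minimum defining $\mathcal K$. Then $\phi(k\delta)-\chi_k$ is nondecreasing in $k$. Calling its final value $d$, we have
\[
\Sigma=\int_0^1\Pi(\dot\xi,\dot\phi)\,ds+\kappa d,\qquad\phi(k\delta)-U(k\delta,\xi_k)\leq d+\delta.
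\]
It remains to control $\phi-U$ between the grid times. Finiteness of $\Pi$ gives $\phi(s')-\phi(s)\geq(\xi(s')-\xi(s))^-$ for $s<s'$. The Hopf--Lax formula and the bound $f^*(v)\leq v^-+1/4$ give
\[
U(s',\xi(s'))-U(s,\xi(s))\leq(\xi(s')-\xi(s))^-+(s'-s)/4.
\]
Taking for $s'$ the next grid time, we get $\phi(s)-U(s,\xi(s))\leq d+2\delta$ for all $s$. Hence $\Sigma\geq J_u(x)-2\kappa\delta$. Letting $L\to\infty$ and $m\to\infty$ proves the upper bound in \eqref{main} for $x<1$.

\subsection{Lower bound on the probability}

We first treat paths that stay strictly below the obstacle.

\begin{proposition}\label{prop_strict}
Let $(\xi,\phi)$ be Lipschitz, with $u(\xi(0))\leq\phi(0)$ and $\phi(s)<U(s,\xi(s))$ for all $s\in[0,1]$. Then
\[
\liminf_{N\to\infty}\frac1N\log\P(Q_N>N\xi(1))\geq-\int_0^1\Pi(\dot\xi,\dot\phi)\,ds.
\]
\end{proposition}

\begin{proofof}{Proposition}{prop_strict}
We may assume that the integral is finite. Take $L\geq\max(0,\max\xi)+2$, and lower $u^+$ by giving it slope $-1$ beyond $L$. In this proof $U$ denotes the evolution of the lowered profile. It is unchanged along the path, and has slope $-1$ on $[L+1,\infty)$.

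Choose $\ell\in(0,1/4)$ such that $U(s,\xi(s))-\phi(s)\geq4\ell$ for all $s$. Then choose $\delta=1/m$ so small that $\xi$ varies by at most $\ell/2$ in time $\delta$, and that \eqref{chain} is at most $e^{-2N}$ for $t=\delta N$ and $n\geq\ell N/3$. Set $\eps=\ell/(2m+2)$, $\xi_k=\xi(k\delta)$ and $\phi_k=\phi(k\delta)$. We omit integer parts.

Given a state $(H,Q)$, let $H^+$ be the height function equal to $H$ on $[Q,\infty)$ and of slope $-1$ on $(-\infty,Q]$. Call the state {\em $k$-good} if
\begin{align}
H(N\xi_k)&\leq N\big(\phi_k+(k+1)\eps\big),\label{good1}\\
H^+(Ny)&\geq N\big(U(k\delta,y)-(k+1)\eps\big)\quad\mbox{for all }y.\label{good2}
\end{align}
The initial state is $0$-good for large $N$. We claim that from any $k$-good state, with probability at least
\begin{equation}\label{step}
\exp\Big[-N\delta\,\Pi\Big(\frac{\xi_{k+1}-\xi_k}\delta,\frac{\phi_{k+1}-\phi_k}\delta\Big)-o(N)\Big],
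\end{equation}
the state after time $\delta N$ is $(k+1)$-good and has $Q>N\xi_{k+1}$. The proposition then follows from the Markov property and Jensen's inequality.

Put $y_*=\xi_k+2\ell$, and consider two events for the marks of this time step. Let
\[
A=\big\{W^{N\xi_k}_{\delta N}(N\xi_{k+1})\leq N(\phi_{k+1}-\phi_k+\eps/2)\big\}.
\]
Let $B$ be the event that the height function started from the integer part of the right side of \eqref{good2} is, at time $\delta N$, at least $N(U((k+1)\delta,y)-(k+2)\eps)$ at all points $Ny$ with $y\in[y_*,L+1]$. Since $U$ has slope $-1$ beyond $L+1$, this inequality then holds for all $y\geq y_*$.

By Lemma \ref{lem_wedge}, $\P(A)$ is bounded below by \eqref{step}, which is at least $e^{-N}$ for large $N$. By (HL), $\P(B)\to1$. Up to events of probability $O(e^{-2N})$, $A$ is determined by the marks to the left of $N(\xi_k+\ell)$, and $B$ by those to the right. Hence $\P(A\cap B)\geq\P(A)/2$ for large $N$.

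Let $H$ and $H^+$ evolve for time $\delta N$, and call the results $\hat H$ and $\hat H^+$. By \eqref{wedge_bound} and monotonicity, on $A\cap B$ we have
\begin{equation}\label{after}
\hat H\mbox{ satisfies \eqref{good1} at step }k+1,\qquad
\hat H^+\mbox{ satisfies \eqref{good2} at step $k+1$ for }y\geq y_*.
\end{equation}
Since $\xi_{k+1}<y_*\leq\xi_{k+1}+5\ell/2$, the event \eqref{after} implies
\[
\hat H^+(Ny_*)-\hat H(Ny_*)\geq N\big(4\ell-5\ell/2-2(m+1)\eps\big)=N\ell/2.
\]
So the two configurations have a discrepancy to the right of $Ny_*$.

The event \eqref{after} depends only on the trajectories of the two heights, and $Q$ was initially their rightmost discrepancy. By Lemma \ref{lem_rank}(i), it is again the rightmost one with conditional probability at least $1-e^{-\kappa}$. In that case $Q>Ny_*$ and $\hat H=\hat H^+$ on $[Q,\infty)$. The function $H^+$ built from the new state therefore dominates $\hat H^+$, so it satisfies \eqref{good2} for $y\geq y_*$. It has slope $-1$ to the left of $Ny_*$, so it satisfies \eqref{good2} there as well. This proves the claim.
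\end{proofof}

Now let $(\xi,\phi)$ be any path to $x<1$ with finite cost, and let $d=\max_s[\phi(s)-U(s,\xi(s))]^+$. Note that $\phi\geq0$, since $\phi(0)\geq0$ and $\phi$ is nondecreasing. Let $w(s,y)=sf^*(y/s)$, with $w(0,y)=y^-$, be the macroscopic wedge.

\head{Reduction to paths below the wedge.}
We claim that, without increasing either term in \eqref{def_J}, we may assume
\begin{equation}\label{below}
\phi(s)\leq w(s,\xi(s))\quad\mbox{and}\quad\xi(s)\leq s\qquad\mbox{for all }s.
\end{equation}
Let $s_0$ be the last time at which $\phi(s)\geq w(s,\xi(s))$, with $s_0=0$ if there is none. For $s>s_0$ we have $0\leq\phi(s)<w(s,\xi(s))$, which forces $\xi(s)<s$. If $s_0=0$ we are done.

Otherwise $v:=\xi(s_0)/s_0\leq1$, by continuity if $s_0<1$ and because $x<1$ if $s_0=1$. On $[0,s_0]$ replace the path by $(vs,sf^*(v))$. It starts at $(0,u(0))$, joins the old path continuously when $s_0<1$, and has $\Pi=0$. By the Hopf--Lax formula, $sf^*(v)-U(s,vs)$ is nondecreasing in $s$. At $s_0$ it is at most $d$. This proves the claim.

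\head{Deletion of particles.}
Fix $\eps>0$. Delete the first $\lceil(d+\eps)N\rceil$ particles to the right of the origin, or all of them if there are fewer. Delete also the particles in $(N(\xi(0)-\eps),N\xi(0)]$. By Lemma \ref{lem_rank}(iii), this costs at most a factor $e^{-\kappa(d+2\eps)N-O(1)}$ in a lower bound.

The new profile $\tilde u$ satisfies $\tilde u(\xi(0)-\eps)=\phi(0)$ and $\tilde u^+=\min(w(0,\cdot),u^++d+\eps)$. Its obstacle is therefore
\[
\tilde U=\min(w,\,U+d+\eps).
\]
The function $w(s,\cdot)$ is strictly decreasing on $(-\infty,s]$, and $U(s,\cdot)$ is nonincreasing. So \eqref{below} gives $\phi(s)<\tilde U(s,\xi(s)-\eps)$ for all $s$. Apply Proposition \ref{prop_strict} to $(\xi-\eps,\phi)$ and optimize over the path:
\begin{equation}\label{almost}
\liminf_{N\to\infty}\frac1N\log\P(Q_N>(x-\eps)N)\geq-J_u(x)-2\kappa\eps.
\end{equation}
Finally, replacing $\xi(s)$ by $\xi(s)+\eps s$ does not increase $\Pi$ and lowers the obstacle by at most $\eps$. Thus $J_u(x+\eps)\leq J_u(x)+\kappa\eps$. Using \eqref{almost} at $x+\eps<1$ and letting $\eps\to0$ completes the proof of \eqref{main} for $x<1$.

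\section{The case $x\geq1$}\label{sec_fast}

\subsection{Preliminaries}

Since $f^*(x)=0$, the function $U(s,xs)$ is nonincreasing in $s$, and $U(1,x)\leq0$. The path $(xs,0)$ therefore costs $-\kappa U(1,x)$. Every path of finite cost has $\phi(1)\geq0$, and so costs at least this much. Hence $J_u(x)=-\kappa U(1,x)$.

We use G\"artner's transformation (\cite{gar}). The generator maps $Z(y)=e^{-\kappa H(y)}$ to $p(Z(y-1)-Z(y))+q(Z(y+1)-Z(y))$. Consequently $\E e^{-\kappa H_t(y)}=\E e^{-\kappa H_0(y-X_t)}$, where $X$ is the free walk started at $0$. The height started from $H_0+1_{(-\infty,0)}$ is $H_t(y)+1_{\{Q_t>y\}}$. Subtracting the two identities gives, for $y\in\Z$,
\begin{equation}\label{dual}
\E\big[e^{-\kappa H_t(y)};\,Q_t>y\big]=\E\big[e^{-\kappa H_0(y-X_t)};\,X_t>y\big]\leq\P(X_t>y).
\end{equation}

\subsection{Upper bound on the probability}

By Lemma \ref{lem_speed}, $H_N(\lfloor xN\rfloor)\leq N(U(1,x)+\eps)$ outside an event of superexponentially small probability. By \eqref{dual} and Cram\'er's theorem,
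\[
\limsup_{N\to\infty}\frac1N\log\P(Q_N>xN)\leq\kappa(U(1,x)+\eps)-R(x).
\]
Let $\eps\to0$, and note that $R(1)=0$.

\subsection{Lower bound on the probability}

We clear a corridor and let $Q$ run through it as a free walk. Fix $v>x$ and $\eps>0$, and let $d=-U(1,v)$. Delete the first $\lceil(d+\eps)N\rceil$ particles to the right of the origin, and the particles in $[-\eps N,0)$. By Lemma \ref{lem_rank}(iii) this costs at most a factor $e^{-\kappa(d+2\eps)N-O(1)}$.

The new profile $\tilde u$ satisfies $\tilde u(-\eps)=0$ and $\tilde u\geq\min(0,u^++d+\eps)$. The first property gives $S_s\tilde u(y)\leq0$ for $y\geq s-\eps$. The second gives $S_s\tilde u(y)\geq0$ for $y\leq vs+\eps$ and $s\leq1$, because $U(s,vs)\geq-d$. So $S_s\tilde u$ vanishes on $[vs-\eps,vs+\eps]$.

Choose $\delta=1/m$ so small that $v\delta\leq\eps/8$ and that \eqref{chain} tends to $0$ for $t=\delta N$ and $n=\eps N/4$. Call a sequence of states {\em $k$-regular} if the rescaled heights converge to $S_{k\delta}\tilde u$ and $Q/N\to vk\delta$. The modified initial state is $0$-regular. In a $k$-regular state there are $o(N)$ particles within distance $\eps N$ of $vk\delta N$. Delete them, at a cost $e^{-o(N)}$. The state remains $k$-regular.

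Let $\Lambda$ be the interval of radius $\eps N/2$ around $vk\delta N$. Consider the event that, during the next time $\delta N$, no particle comes within distance $2$ of $\Lambda$, and the final heights are within $o(N)$ of their limit. This event is determined by the marks outside $\Lambda$. Its probability tends to $1$, by \eqref{chain} and (HL).

Independently, a free walk started at $Q$ and driven by the marks in $\Lambda$ stays in $\Lambda$ and moves by $v\delta N+o(N)$ with probability $e^{-N\delta R(v)-o(N)}$. When both events occur, this walk is the second class particle and the new state is $(k+1)$-regular. After $m$ steps we obtain
\[
\liminf_{N\to\infty}\frac1N\log\P(Q_N>xN)\geq-R(v)+\kappa U(1,v)-2\kappa\eps.
\]
Let $\eps\to0$ and $v\downarrow x$. This completes the proof of Theorem \ref{th_general}.

\appendix
\section{Explicit minimizers for Bernoulli data}\label{sec_bern}

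Profiles with $u(0)=0$ form a compact metric space under locally uniform convergence. By Mogulskii's theorem, the rescaled initial height satisfies a large deviation principle on this space, with rate
\[
\mathcal H(u)=\mathcal H_l(u)+\mathcal H_r(u)=\int_{-\infty}^0h(-u'\,|\,\rho_l)\,dy+\int_0^\infty h(-u'\,|\,\rho_r)\,dy,
\]
where $h(\cdot\,|\,\cdot)$ is the Bernoulli relative entropy. Theorem \ref{th_general} holds along every convergent sequence of initial data. By compactness the convergence in \eqref{main} is therefore uniform, and $I_u$ is continuous in $u$. Laplace's method gives
\begin{equation}\label{contraction}
\lim_{t\to\infty}\frac1t\log\P(Q_t>vt)=-R(v)1_{\{v>1\}}-\inf_u\,[\mathcal H(u)+J_u(v)].
\end{equation}

We compute the infimum with the following two inequalities:
\begin{align}
\Pi(v,j)&=\int_\R[j_v(\theta)-j]^+d\theta\geq\int_{a-\mu}^a(j_v(\theta)-j)\,d\theta,\label{cal1}\\
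h(\rho\,|\,\varrho(\theta_2))&\geq\int_{\theta_1}^{\theta_2}(\varrho(\theta)-\rho)\,d\theta.\label{cal2}
\end{align}
The first is an equality if $j=j_v(a)=j_v(a-\mu)$, and the second if $\rho=\varrho(\theta_1)$. Inequality \eqref{cal1} is the counterpart, for an antishock, of the comparison between $\sigma$ and $\pi$ in \cite[Section 3.1]{bah}. We write $c(\theta)=\int_{\theta-\mu}^\theta\varrho$, which increases strictly with $\theta$.

\head{The right half-line.}
Suppose that $\mu>0$ and $f'(\varrho(\theta_r-\mu))\leq v$. Let $\Theta=[\theta_r-\mu,\theta_r]$. We claim that
\begin{equation}\label{right}
\max_u\,[\mu U(1,v)-\mathcal H_r(u)]=\int_\Theta j_v(\theta)\,d\theta.
\end{equation}
For $\theta\in\Theta$ put $y_\theta=v-f'(\varrho(\theta))$, which is nonnegative and increasing in $\theta$. The Hopf--Lax formula gives
\begin{equation}\label{hl_theta}
U(1,v)\leq u(y_\theta)+f^*(v-y_\theta)=j_v(\theta)+\int_0^{y_\theta}(\varrho(\theta)+u'(z))\,dz.
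\end{equation}
Integrate over $\Theta$ and exchange the two integrals. For fixed $z\geq0$, the set $\{\theta\in\Theta:y_\theta>z\}$ is an interval from some $\theta(z)$ to $\theta_r$. So \eqref{cal2} yields the inequality $\leq$ in \eqref{right}.

For equality, consider the following affine solutions of the Hopf--Lax evolution:
\[
P_\theta(s,z)=j_v(\theta_r-\mu)-(1-s)j_v(\theta)+\varrho(\theta)(vs-z).
\]
Take $u(z)=\min_{\theta\in\Theta}P_\theta(0,z)$ for $z\geq0$. The minimum is attained at $\theta(z)$. Thus $u(0)=0$ and $-u'(z)=\varrho(\theta(z))$, so \eqref{cal2} is an equality. Also $u^+\geq\min_\Theta P_\theta(0,\cdot)$ on $\R$, and hence $U\geq\min_\Theta P_\theta$. Since $j_v$ decreases on $\Theta$, this gives
\begin{equation}\label{plane}
U(s,z)\geq P_{\theta_r-\mu}(s,z)=sj_v(\theta_r-\mu)+\varrho(\theta_r-\mu)(vs-z)\qquad\mbox{for }z\leq vs,\ s\leq1.
\end{equation}
As $u(y_\theta)=P_\theta(0,y_\theta)$, the right side of \eqref{hl_theta} equals $j_v(\theta_r-\mu)$. By \eqref{plane}, \eqref{hl_theta} is then an equality. This proves \eqref{right}. With $\mu=\kappa$, it settles the case $v\geq1$ of \eqref{def_I}.

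\head{The parameters.}
Let $v_0<v<1$, and take $\mu,a$ from \eqref{roots}. Then $a\leq\theta_l$, $a\leq\theta_r-\mu$, and
\begin{align}
\varrho(a)+\varrho(a-\mu)&\leq1-v,\quad\mbox{with equality if }a<\theta_l,\label{p1}\\
\varrho(a-\mu)+\varrho(\theta_r-\mu)&\geq1-v,\quad\mbox{with equality if }\mu<\kappa.\label{p2}
\end{align}
Indeed \eqref{p1} is the definition of $a$. Put $b=\min(\theta_l,\theta_r-\mu)$. By the definition of $\mu$, \eqref{p2} holds with $b$ in place of $a$. This implies $\bar a\leq\theta_r-\mu$, and so $a\leq b$. If $\mu<\kappa$ it also implies $b\leq\bar a$, and so $a=b$. If $a<b$, then $a=\bar a$, and \eqref{p2} follows from equality in \eqref{p1}.

In particular $\varrho(\theta_r-\mu)\geq(1-v)/2$, so \eqref{right} applies.

\head{Lower bound on the infimum.}
Take any $u$ and any path to $v$, and let $y=\xi(0)\leq0$. Integrating \eqref{cal1} along the path gives
\[
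\int_0^1\Pi(\dot\xi,\dot\phi)\,ds\geq\int_{a-\mu}^aj_v\,d\theta-|y|c(a)-\mu\big(\phi(1)-u(y)\big).
\]
The second term in \eqref{def_J} is at least $\mu(\phi(1)-U(1,v))$. By \eqref{cal2}, $\mathcal H_l(u)\geq|y|c(\theta_l)-\mu u(y)$. Add these three bounds, and use \eqref{right} and $c(\theta_l)\geq c(a)$. This gives $\mathcal H(u)+J_u(v)\geq I(v)$.

\head{The minimizer.}
Let $v'=1-\varrho(a)-\varrho(a-\mu)$ and $y=v-v'$. By \eqref{p1}, $y\leq0$, and $y=0$ if $a<\theta_l$. Give $u$ the density $\rho_l$ on $(-\infty,y)$, the density $\varrho(a-\mu)$ on $(y,0)$, and the optimal density found above on $(0,\infty)$. Take the straight path
\[
\xi(s)=y+v's\leq vs,\qquad\phi(s)=sj_v(a-\mu)+\varrho(a-\mu)(vs-\xi(s)).
\]
Then $\phi(0)=u(y)$ and $\dot\phi=j_{v'}(a-\mu)=j_{v'}(a)$. So the bounds on $\int\Pi$ and on $\mathcal H_l$ are equalities, and $|y|(c(\theta_l)-c(a))=0$.

Put $d=j_v(a-\mu)-j_v(\theta_r-\mu)$. By \eqref{p2}, $d\geq0$, and $d=0$ if $\mu<\kappa$. By \eqref{plane}, $\phi(s)-U(s,\xi(s))\leq sd$, with equality at $s=1$. The second term in \eqref{def_J} therefore equals $\kappa d=\mu(\phi(1)-U(1,v))$. All the bounds are attained, and the right side of \eqref{contraction} is $-I(v)$.

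\begin{proofof}{Theorem}{th_bern}
We have identified the limit for $v>v_0$. The tail is monotone in $v$, and $I(v)\to0$ as $v\downarrow v_0$ because $\mu\to0$. So the limit vanishes for $v\leq v_0$.

For $v_0<v<1$ and $\tilde v>v$, the lower bound on the infimum remains valid at $\tilde v$ with the parameters $\mu,a$ of $v$. It gives $I(\tilde v)\geq I(v)+(\tilde v-v)(c(\theta_r)-c(a))>I(v)$. On $[1,\infty)$ strict monotonicity is clear from \eqref{def_I}.

The upper bound in \eqref{local} follows from the tail estimate and the continuity of $I$. For the lower bound, let $t'=(1-\eps)t$. By strict monotonicity, $Q_{t'}\in(vt',(v+\eps)t']$ with probability $e^{-t'I(v)+o(t)}$. On this event $Q_{t'}$ is at some distance $k\leq C\eps t$ from $\lfloor vt\rfloor$. Since its jump rates lie in $[q,p]$, it makes exactly the $k$ required jumps in the remaining time with probability at least $e^{-2p\eps t}(q\eps t)^k/k!\geq e^{-C'\eps t}$. Let $\eps\to0$.
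\end{proofof}

\begin{proofof}{Corollary}{cor}
(i) Conditioning on $\eta_0(0)$ gives ${\rm Cov}(\eta_t(y),\eta_0(0))=f(\rho)\P(Q_t=y)$, so the limit follows from \eqref{local}. For $v$ near $v_0$ we have $a=\theta_r-\mu$ and $v-v_0\sim3\mu f(\rho)$. Also $j_v(\theta)=f^*(v)-(\varrho(\theta)-(1-v)/2)^2$, whose maximum lies at $\theta_r-3\mu/2+o(\mu)$. Expanding \eqref{def_I} gives $I(v)\sim f(\rho)^2\mu^3$.

(ii) In this range $a=\theta_l$ and $\mu=\bar\mu$. Let primes denote quantities computed with the densities $\rho_l'=\varrho(\theta_l-\mu)$ and $\rho_r'=\varrho(\theta_r-\mu)$, and let $\lambda=c(\theta_r)-c(\theta_l)$. Direct substitution gives
\[
D'_\pm=D_\pm e^{\pm\lambda},\qquad D'_+-D'_-=1-\rho_l'-\rho_r'=v,
\]
\[
(D'_++D'_-)-(D_++D_-)=(\rho_r-\rho_l)-(\rho_r'-\rho_l').
\]
Formula \eqref{def_I} thus reads $I(v)=\lambda v-D_+(e^\lambda-1)-D_-(e^{-\lambda}-1)$. By the second identity, $\lambda$ maximizes this expression.
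\end{proofof}

\end{document}
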